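# Minimal Triangulation in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic combinatorial algorithm that computes a minimal elimination ordering of any graph with n vertices and m edges in O(min{n + m log n, n²}) time. The best previous bounds were O(nm), from 1976, and O(n^ω log n), from 2005, where ω is the matrix multiplication exponent. As a consequence, the clique separator decomposition of a connected graph can be computed in O(m^{2ω/(ω+1)} log n) time. In contrast, deciding whether a *given* ordering is minimal requires m^{2−o(1)} time under the strong exponential time hypothesis.

## 1. Introduction

A graph is *chordal* if it has no chordless cycle of length at least four. A *triangulation* of G = (V,E) is a chordal supergraph H on the same vertex set. It is *minimal* if no proper subgraph of H is a triangulation of G.

Given an ordering π of V, process the vertices in that order, each time making the later neighbours of the current vertex a clique. The resulting graph G_π is the nonzero pattern produced by symmetric Gaussian elimination. The ordering π is a *minimal elimination ordering* if G_π is a minimal triangulation.

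The ordering is the natural compact output, because some graphs with O(n) edges have only triangulations with Ω(n²) edges. From π one can list the m⁺ edges of G_π in O(n + m⁺) time [RTL76].

### Previous results

Throughout, ω ≥ 2 is any constant such that n × n matrices can be multiplied in O(n^ω) time. The known bounds for general connected graphs are as follows; see the survey [Heg06].

| Source | Time |
|---|---|
| Rose, Tarjan and Lueker [RTL76]; Ohtsuki [Oht76] | O(nm) |
| Kratsch and Spinrad [KS06] | O(n^{2.69}) |
| Heggernes, Telle and Villanger [HTV05] | O(n^ω log n) |

Dahlhaus obtained linear time for planar graphs [Dah98] and almost linear time for graphs of bounded degree [Dah02]. Recent work still cites [HTV05] as the best general bound [HSG26]. The recently announced bound of 9/4 on the matrix multiplication exponent [OAI26] would make it n^{2.25+o(1)}.

To our knowledge, three questions were open:

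- Is there an O(n²) algorithm?
- Is there a truly subcubic algorithm that avoids fast matrix multiplication?
- Is there a truly subquadratic algorithm for general graphs with m = O(n)?

### New results

We answer all three questions affirmatively. All our algorithms are deterministic.

**Theorem 1.** A minimal elimination ordering of any graph can be computed in O(n + m log n) time and O(n + m) space. It can also be computed in O(n²) time.

Neither bound uses matrix multiplication, and the second improves on [HTV05] whatever the value of ω. An explicit minimal triangulation with m⁺ edges is obtained in O(min{n + m log n + m⁺, n²}) time.

Our main application is the decomposition by clique minimal separators. Its best known bounds were O(nm) [Tar85, Lei93] and O(n^ω log n) [CD18].

**Theorem 2.** The clique minimal separator decomposition of a connected graph can be computed in O(m^{2ω/(ω+1)} log n) time. Without matrix multiplication it can be computed in O(am log n) ⊆ O(m^{3/2} log n) time, where a is the arboricity.

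Theorem 1 depends on our freedom to choose the triangulation, as the next result shows.

**Theorem 3.** Assume the strong exponential time hypothesis (SETH), and let ε > 0. Given a connected graph G and an ordering π, neither of the following can be done in O(m^{2−ε}) time:

- (a) deciding whether π is minimal;
- (b) finding a minimal ordering π′ with G_{π′} ⊆ G_π.

So Dahlhaus's O(nm) algorithm for (b) [Dah97] is essentially optimal on sparse graphs.

### The idea

Our approach is related to the work of Cummings, Fahrbach and Fatehpuria on minimum degree orderings [CFF21]. They represent fill as a union of cliques. They exploit the fact that, when cliques S and T are merged, only pairs in (S∖T) × (T∖S) can be missing. They also trace the quadratic hardness of minimum degree to the *clique union problem*: deciding whether polylogarithmically many cliques cover all pairs.

We avoid the hard case of their problem with a design rule: **no subproblem carries more than two cliques of fill**. For two cliques, the clique union problem is a single minimum degree query in the bipartite graph between S∖T and T∖S. If no pair is missing, we merge the cliques without adding fill. Otherwise the query leads to a minimal separator Z lying between S and T. Making Z a clique leaves two subproblems, each again with only two cliques.

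Triangulating by completing minimal separators is classical [PS97, Heg06], and [HTV05] also finds separators by growing connected sets. We grow two sets in lockstep and pay only for the smaller, a device due to Even and Shiloach [ES81].

### Notation

The neighbourhood N(v) and the degree deg(v) always refer to the input graph G. We write vol(U) = Σ_{u∈U} deg(u), and K_U for the complete graph on U.

An ordering is a *perfect elimination ordering* (PEO) of a graph if the later neighbours of every vertex form a clique. A graph is chordal if and only if it has a PEO, and G_π is the least supergraph of G having π as a PEO [RTL76]. Hence every PEO of a minimal triangulation of G is a minimal elimination ordering.

## 2. The algorithm

An *instance* is a triple (W,S,T) with S,T ⊆ W ⊆ V. It partitions W into four *classes*:

P = S∖T,  Q = T∖S,  R = S∩T,  I = W∖(S∪T).

We require N(w) ⊆ W for every w ∈ I. The *graph of the instance* is

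Γ = G[W] ∪ K_S ∪ K_T.

An edge of G[W] is *live* if it lies neither inside S nor inside T. A live edge either has an end in I or joins P to Q. Edges of the second kind are *cross edges*.

A *solution* is an ordering σ of W∖S such that σ followed by S is a PEO of some minimal triangulation of Γ. The order within S is irrelevant, since S is a clique of Γ. A solution of (V,∅,∅) is therefore a minimal elimination ordering of G.

Below, a dot denotes concatenation, and the set X is listed in any order.

**Solve(W,S,T).** The classes always refer to the current W, S and T.

1. If W = S, return the empty ordering.
2. *(Restart.)* If Q = ∅, choose any v ∈ I and replace T by {v}.
3. *(Prune; optional.)* Remove from W and S every vertex of P that meets no live edge.
4. If P = ∅, put X = Q. Otherwise choose s ∈ P with the fewest cross edges, and put X = N(s) ∩ Q.
5. *(Merge.)* If X = Q, return Solve(W, S∪X, T) · X.
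6. *(Split.)* Otherwise put

   D₀ = Q∖X,  A₀ = {p ∈ P : N(p) ∩ D₀ = ∅},  B = P∖A₀.

   Run Grow to partition I into I₁, Y and I₂. Put

   U₁ = A₀ ∪ I₁,  U₂ = D₀ ∪ I₂,  Z = R ∪ B ∪ X ∪ Y.

   Compute σ₁ = Solve(U₁∪Z, S∪X, Z) and σ₂ = Solve(U₂∪Z, Z, T). Return σ₂ · σ₁ · X.

**Grow.** Start with two *sides* A = A₀ and D = D₀, and with Y = ∅. A vertex of I is *free* if it is not in A ∪ D ∪ Y.

In one move, a side *decides* a free vertex w that has a G-neighbour in that side. If w also has a G-neighbour in the other side, then w joins Y. Otherwise w joins the deciding side.

Moves may be made in any order. We may stop whenever some side is *exhausted*, meaning that no free vertex has a G-neighbour in it.

- If we stop because A is exhausted, put I₁ = A ∩ I and I₂ = I∖(I₁ ∪ Y).
- If we stop because D is exhausted, put I₂ = D ∩ I and I₁ = I∖(I₂ ∪ Y).

The order of the moves does not affect correctness. We specify it in Sections 5 and 6.

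In a split, U₁, Z and U₂ partition W. We call the two recursive instances *child 1* and *child 2*. Their classes are:

| | P | Q | R | I |
|---|---|---|---|---|
| child 1 | A₀ | Y | R ∪ B ∪ X | I₁ |
| child 2 | B ∪ Y | D₀ | R ∪ X | I₂ |

## 3. Correctness

**Lemma 4.** In a split, the following hold when Grow stops.

- (a) Every vertex of A₀ is adjacent in G to every vertex of X.
- (b) Γ has no edge between U₁ and U₂.
- (c) The sets A ⊆ U₁ and D ⊆ U₂ are nonempty and connected in Γ. Every vertex of Z has a Γ-neighbour in each of them.

*Proof.* (a) If p ∈ A₀, then N(p) ∩ Q ⊆ X. By the choice of s, we have |N(p) ∩ Q| ≥ |X|. So N(p) ∩ Q = X.

(b) The set U₂ avoids S and the set U₁ avoids T, so only edges of G matter. There is no edge between A₀ and D₀, and no move creates an edge between A and D. One of U₁, U₂ is the exhausted side. The other consists of the opposite side and the free vertices, and none of these has a G-neighbour in the exhausted side.

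(c) We have s ∈ A₀, and D₀ ≠ ∅ because X ≠ Q. Both A₀ and D₀ are cliques of Γ, and moves preserve connectivity. Now consider the four parts of Z.

- A vertex of R is adjacent to A₀ through K_S and to D₀ through K_T.
- A vertex of B is adjacent to A₀ through K_S, and has a neighbour in D₀ by definition.
- A vertex of X is adjacent to s, and to D₀ through K_T.
- A vertex of Y has a neighbour in both sides by construction. ∎

By (b), both children satisfy the requirement on the neighbours of their class I, so they are instances. Steps 2, 3 and 5 also preserve this requirement. The recursion terminates, because |W| + |W∖S| decreases in every recursive call.

**Lemma 5.** Solve returns a solution.

*Proof.* We use induction on the recursion. Step 1 is clearly correct.

*Restart.* Here T ⊆ S and W ≠ S. So v exists, and replacing T by {v} does not change Γ.

*Prune.* All Γ-neighbours of a removed vertex lie in S. Let σ solve the pruned instance, with minimal triangulation H′. Then H = H′ ∪ K_S contains Γ and has σ · S as a PEO. Any triangulation of Γ inside H contains K_S. By the minimality of H′, it also induces H′ on the remaining vertices. So it equals H.

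*Merge.* If X = Q, then every vertex of P is adjacent to every vertex of Q, by the choice of s. So S ∪ X is already a clique of Γ. The new instance has the same graph Γ, and its solution followed by X solves the old instance.

*Split.* Let Wᵢ = Uᵢ ∪ Z and Γᵢ = Γ[Wᵢ] ∪ K_Z. We first check that Γᵢ is the graph of child i.

Since T ⊆ W₂ and S ∩ W₂ ⊆ Z, we have Γ₂ = G[W₂] ∪ K_Z ∪ K_T, as required. Since S ⊆ W₁ and T ∩ W₁ ⊆ Z, we have Γ₁ = G[W₁] ∪ K_S ∪ K_Z. Moreover, S ∪ X is a clique of Γ₁, by Lemma 4(a) and because (S∖A₀) ∪ X ⊆ Z. So Γ₁ is the graph of child 1.

Let Hᵢ be the minimal triangulation of Γᵢ that witnesses σᵢ, and put H = H₁ ∪ H₂. Then H[Wᵢ] = Hᵢ, and H has no edge between U₁ and U₂. By Lemma 4(b), H contains Γ.

Consider the ordering σ₂ · σ₁ · X · S of W. Each vertex of U₂ has the same later neighbours as in the PEO σ₂ · Z of H₂. The remainder σ₁ · X · S is a PEO of H₁. So the ordering is a PEO of H, and H is chordal.

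It remains to prove minimality. Let H′ be chordal with Γ ⊆ H′ ⊆ H. Suppose that two vertices x,y ∈ Z are nonadjacent in H′. By Lemma 4(c), each of H′[A ∪ {x,y}] and H′[D ∪ {x,y}] contains an x–y path. Take a shortest path in each. There is no edge between A and D, so the two paths form a chordless cycle of length at least four. This is a contradiction.

Hence Z is a clique of H′. Then H′[Wᵢ] is a triangulation of Γᵢ contained in Hᵢ, so it equals Hᵢ. Therefore H′ = H. ∎

## 4. Accounting

For a split, let μᵢ be the number of live edges of child i. The table of classes and Lemma 4(b) give the following description.

> **(L)** Delete the cross edges at X from the live edges of the parent. The live edges of child i are exactly the remaining edges with an end in Uᵢ. Every other remaining edge lies inside Z and has an end in Y.

In particular, the two children have disjoint sets of live edges. Steps 2, 3 and 5 never create a live edge.

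**Lemma 6.** Over the whole execution of Solve(V,∅,∅):

- (a) Each vertex belongs to X in exactly one call. Each vertex is the restart vertex v, or belongs to Y, in at most one call.
- (b) There are at most 6n + 1 calls.
- (c) The sum of |U₁||U₂| over all splits is at most n².
- (d) The sum of min(μ₁,μ₂) over all splits is O(m log n).

*Proof.* (a) The output is an ordering of V obtained by concatenating the sets X. For the second claim, the classes I of the children of a call are disjoint subsets of its own class I. They contain neither its restart vertex nor any vertex of its set Y.

(b) At most 2n calls have X ≠ ∅ or Y ≠ ∅, and these include all merges. Consider a split with X = Y = ∅. Its child 2 has class Q equal to D₀ ≠ ∅, and class P equal to B. Every vertex of B has a cross edge in that child, so the child selects a nonempty X. Hence there are at most n such splits. In total at most 3n calls recurse, each at most twice.

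(c) Let ν count the nonadjacent pairs of vertices in a graph. Steps 2, 3 and 5 do not increase ν(Γ). In a split, Γ₁ and Γ₂ overlap in a clique, and all pairs in U₁ × U₂ are nonadjacent in Γ. Hence

ν(Γ₁) + ν(Γ₂) + |U₁||U₂| ≤ ν(Γ).

Summing over the recursion proves the claim.

(d) Charge one unit to each live edge of the child with fewer live edges. The calls in which a fixed edge is live form a path in the recursion tree. Along this path the number of live edges never increases, and it at least halves whenever the edge is charged. So each edge is charged at most log₂ m times. ∎

## 5. Implementation in O(n²) time

Build the adjacency matrix of G, and omit step 3. Store the four classes of an instance as lists. For each p ∈ P, store the counter c(p) = |N(p) ∩ Q|.

After a restart, the counters are computed in O(n) time. After a merge, they are zero. In a split, they are computed as follows.

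- In child 1, a vertex p ∈ A₀ has counter |N(p) ∩ Y|.
- In child 2, a vertex p ∈ B has counter c(p) − |N(p) ∩ X|.
- In child 2, a vertex y ∈ Y has counter |N(y) ∩ D₀|.

Apart from Grow, a call therefore takes O(n(1 + |X| + |Y|)) time. This sums to O(n²) by Lemma 6(a,b).

In Grow, the two sides take turns. On its turn, a side picks one of its unscanned vertices u, runs through I, and decides every free neighbour of u. A vertex is decided by testing it against all vertices of the other side. We stop as soon as one side has no unscanned vertex. That side is exhausted.

There are at most 2 min(|U₁|,|U₂|) + 1 turns. Apart from decisions, each costs O(1 + |I|) = O(|U₁| + |U₂| + |Y|). A decision costs O(|U₂|) if the vertex joins A, O(|U₁|) if it joins D, and O(n) if it joins Y.

So Grow takes O(|U₁||U₂| + n|Y|) time. This sums to O(n²) by Lemma 6(a,c), which proves the second bound of Theorem 1.

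## 6. Implementation in O(n + m log n) time

Isolated vertices of G can be placed first in the ordering, so assume there are none. We now use step 3. The set Z may be large, and we never list it.

### Data structure

An instance is stored as the graph L of its live edges. We use doubly linked adjacency lists, with the two occurrences of each edge linked to each other.

A vertex has a *record* exactly when it meets a live edge. Thus each w ∈ I has a record, and that record holds all deg(w) edges at w. Vertices of Q without a record are kept in a list Q°. Vertices of S without a record are not stored.

Each record stores its class and belongs to a doubly linked list for that class. A record p of class P keeps its cross edges in a separate list, together with their number c(p).

The records of class P are grouped into buckets by the value of c. The nonempty buckets form a sorted doubly linked list. Each of the following then takes constant time: finding a minimum, changing a counter by one, inserting a record with counter zero, and deleting a record.

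### Steps 1 to 5

The tests in steps 1 and 2 take constant time.

A restart relabels every record of class R as P. Records only ever receive the label R one at a time, so we charge this relabelling to the operation that assigned the label. The restart then gives v the class Q and scans its edges to register the new cross edges. This takes O(deg(v)) time.

Step 3 needs no work, because the pruned vertices are not stored. After it, every vertex of P has a record.

In step 4, we read X from the cross list of s, or take all of Q if P is empty. We then move the vertices of X to class R and delete their cross edges. This takes O(1 + vol(X)) time.

If no vertex of class Q remains, the call is a merge, and the structure already represents its child. Otherwise the call is a split. The records of A₀ now form the bucket with counter zero, and the records of D₀ form the list of class Q. Either collection may be empty.

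### Grow

We mark vertices of I as they join A, D or Y. Membership of a record in either side can then be tested in constant time.

A *task* of a side is a pair (u,uw), where u belongs to that side and uw is an edge of L. To execute the task, decide w if it is free, by scanning the edges at w. If w is not free, do nothing. The *price* of the task is 1 + deg(w) if w is currently free, and 1 otherwise. Execution takes time proportional to the price.

Each side enumerates its tasks lazily. It first runs through its initial records, and then through a queue of the vertices it has gained. Every record has an edge, so the next task is found in constant time.

The *bid* of a side is the total price it has paid so far, plus the current price of its next task. While both sides have a task, the side with the smaller bid executes its next task. Ties are broken arbitrarily. We stop as soon as one side has no task. That side is exhausted.

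**Lemma 7.** The total price paid is at most 8 min(μ₁,μ₂) + 2 vol(Y).

*Proof.* We bound an arbitrary bid of A. Since A ⊆ U₁, statement (L) shows that each task of A is an incidence of a live edge of child 1. So A has at most 2μ₁ tasks.

The vertices w whose degrees contribute to the bid are distinct, since a decided vertex is no longer free. Each has a neighbour in A, so each lies in I₁ ∪ Y by Lemma 4(b). Also vol(I₁) ≤ 2μ₁. Hence every bid of A is at most

2μ₁ + vol(I₁) + vol(Y) ≤ 4μ₁ + vol(Y).

Symmetrically, every bid of D is at most 4μ₂ + vol(Y).

A side executes a task only when its bid is the smaller one, and its total payment then becomes that bid. So each side pays at most 4 min(μ₁,μ₂) + vol(Y). ∎

### Building the children

The exhausted side equals Uⱼ for some j ∈ {1,2}. By (L), its executed tasks list all live edges of child j. We build a new structure for child j from this list. The class of each endpoint is read in constant time from its old class, counter and mark, using the table in Section 2. The list Q° passes to child 2 by moving one pointer.

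We then convert the old structure into that of the other child.

1. Delete the live edges of child j and the records of Uⱼ.
2. If j = 2, relabel the records of B as R. Every vertex of B has a cross edge to D₀, so all of them were found while building child 2.
3. Give the vertices of Y the class P if j = 1, and the class Q if j = 2.
4. Scan the edges at Y. Delete those inside Z, and register those that are now cross edges.

Counters are updated along the way, records left without edges are discarded, and the marks are erased. No vertex of class Q in the other child loses its last edge here. Indeed, if j = 1 then no edge at D₀ is deleted, and if j = 2 then every vertex of Y keeps an edge to A.

By (L) and the table of classes, the result represents the other child. The work is bounded by a constant times 1 + vol(Y) plus the price paid in Grow.

### Total cost

By Lemma 7, the amortized cost of a call is

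O(1 + deg(v) + vol(X) + vol(Y) + min(μ₁,μ₂)),

where terms that do not apply to the call are omitted. By Lemma 6(a,b,d), this sums to O(n + m log n). Orderings are stored as linked lists, so each concatenation takes constant time.

At any moment, the stored instances have disjoint sets of live edges and disjoint lists Q°. The recursion depth is O(n). So the space used is O(n + m). This completes the proof of Theorem 1. ∎

## 7. Clique separator decomposition

Let G be connected, with n ≥ 2. An *atom* is a maximal vertex set that induces a connected subgraph with no clique separator. The task is to compute an *atom tree*: a tree decomposition whose bags are the atoms. The intersections of adjacent bags are then the clique minimal separators. We use two known facts.

**Fact A** [OM02, BPS14]. Take a clique tree of a minimal triangulation of G, that is, a tree decomposition whose bags are its maximal cliques. Contract every tree edge whose two bags intersect in a set that is not a clique of G, uniting the bags. The result is an atom tree of G.

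For an ordering π, let C_v be the component containing v in the subgraph of G induced by v and the earlier vertices. Let M_v be the set of vertices outside C_v with a neighbour in C_v.

**Fact B** [RTL76, Liu90, BP93].

- M_v is the set of later neighbours of v in G_π.
- The *elimination tree*, in which the parent of v is the earliest vertex of M_v, can be computed in O(m log n) time. Its subtree at v has vertex set C_v.
- The bags M_v ∪ {v} form a tree decomposition of G_π on this tree. The bags of v and its parent intersect in M_v.
- For each p having a child v with |M_v| = |M_p| + 1, contract one such edge vp. The result is a clique tree of G_π.

The sets M_v may have total size Θ(n²), so we handle them implicitly.

**Lemma 8.** For any π, one can generate in O(m log n) time a sequence of insertions and deletions on an initially empty set M with two properties. Every M_v occurs as the value of M at a marked moment. Each vertex x is inserted or deleted O(deg(x) log n) times. In particular, all the sizes |M_v| can be computed in O(m log n) time.

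*Proof.* Partition the elimination tree into heavy paths, by joining each nonleaf to a child with a largest subtree. Process each path from bottom to top, starting with C = ∅. At v, add the missing vertices of C_v to C one at a time. By scanning their edges, maintain M as the set of vertices outside C with a neighbour in C. Empty both sets at the end of the path.

A vertex is added to C on at most 1 + log₂ n paths, which gives the time bound. On a single path, x enters and leaves M at most once, and it does so only if a neighbour of x is added to C. ∎

*Proof of Theorem 2.* Compute a minimal ordering by Theorem 1, and then the sequence of Lemma 8. We maintain the number of edges of G inside M. This tells us which sets M_v are cliques of G. It suffices to find |N(x) ∩ M| whenever a vertex x is inserted or deleted.

*Without matrix multiplication.* Orient every edge towards its end of larger degree, breaking ties arbitrarily. Each vertex stores its number of in-neighbours in M. When x is inserted or deleted, scan its out-neighbours, count those in M, and update their counters. The total time is

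O(log n · Σ_{xy∈E} min(deg(x), deg(y))).

The sum is O(am) by [CN85]. It is also O(m^{3/2}); see [CN85] or [CFF21].

*With matrix multiplication.* We split by degree, as in [AYZ97]. Call a vertex *heavy* if its degree exceeds Δ. There are at most 2m/Δ heavy vertices. The method above handles all edges with a non-heavy end in O(mΔ log n) time.

For the edges between heavy vertices, cut the sequence into O((m/Δ) log n) blocks of at most Δ operations. Form the 0–1 matrix whose rows indicate the heavy vertices in M at the start of each block. Multiply it by the adjacency matrix of the heavy vertices, in O((m/Δ)^ω log n) time.

The product gives every required count as of the start of a block. At most Δ adjacency lookups correct a count for the earlier operations in that block. The total time is O((mΔ + (m/Δ)^ω) log n). Taking Δ = ⌈m^{(ω−1)/(ω+1)}⌉ gives the stated bound.

*Listing the atoms.* Facts A and B now determine which edges of the elimination tree to contract. A contracted subtree with vertex set U and top vertex r gives the atom U ∪ M_r, where M_r is a clique of G.

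Every x ∈ M_r has a neighbour in U. Otherwise the clique M_r∖{x} would separate x from U inside the atom. So |M_r| ≤ vol(U), and the atoms have total size O(m). We list them by replaying the sequence with M stored as a linked list. ∎

## 8. Checking minimality is hard

We use the following consequence of the hardness of orthogonal vectors [CFF21, Section 4.2]. Let V₀ have k elements, and let F₁,…,F_d ⊆ V₀ with d = Θ(log² k). Under SETH, for no δ > 0 can one decide in O(k^{2−δ}) time whether every pair of elements of V₀ lies in some Fᵢ.

*Proof of Theorem 3.* We may assume ε < 1, and we discard any empty set Fᵢ. Let G have the vertices V₀ ∪ {w₀,…,w_d}. Join w₀ to all of V₀, and join wᵢ to Fᵢ for each i ≥ 1. This graph is connected and has O(k log² k) edges. Let π list w₀,…,w_d first. Then G_π = G ∪ K_{V₀}.

Suppose that every pair x,y ∈ V₀ lies in some Fᵢ. The only chord of the cycle x, w₀, y, wᵢ in G_π is xy. So every triangulation of G inside G_π contains all these pairs, and π is minimal.

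Suppose instead that some pair x,y lies in no Fᵢ. In G_π − xy, the neighbourhood of each of w₁,…,w_d is a clique. Deleting these vertices leaves a complete graph minus one edge, which is chordal. So G_π − xy is a triangulation of G, and π is not minimal.

An O(m^{2−ε}) algorithm for (a) would therefore contradict SETH.

For (b), note that π is minimal exactly when G_{π′} and G_π have the same number of edges. Each of these numbers is a sum Σ_v |M_v|, which Lemma 8 computes in O(m log n) time. So an algorithm for (b) also solves (a). ∎

## 9. Concluding remark

The O(n²) bound is optimal as a function of n. The O(n + m log n) bound is within a logarithmic factor of the input size, and that factor arises only in Lemma 6(d). We leave open whether O(n + m) time is possible.

## References

- [AYZ97] N. Alon, R. Yuster, U. Zwick. Finding and counting given length cycles. *Algorithmica* 17, 1997.
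- [BP93] J. Blair, B. Peyton. An introduction to chordal graphs and clique trees. In *Graph Theory and Sparse Matrix Computation*, Springer, 1993.
- [BPS14] A. Berry, R. Pogorelcnik, G. Simonet. Organizing the atoms of the clique separator decomposition into an atom tree. *Discrete Appl. Math.* 177, 2014.
- [CD18] D. Coudert, G. Ducoffe. Revisiting decomposition by clique separators. *SIAM J. Discrete Math.* 32, 2018.
- [CFF21] R. Cummings, M. Fahrbach, A. Fatehpuria. A fast minimum degree algorithm and matching lower bound. *SODA* 2021; arXiv, 2019.
- [CN85] N. Chiba, T. Nishizeki. Arboricity and subgraph listing algorithms. *SIAM J. Comput.* 14, 1985.
- [Dah97] E. Dahlhaus. Minimal elimination ordering inside a given chordal graph. *WG* 1997.
- [Dah98] E. Dahlhaus. Minimal elimination of planar graphs. *SWAT* 1998.
- [Dah02] E. Dahlhaus. Minimal elimination ordering for graphs of bounded degree. *Discrete Appl. Math.* 116, 2002.
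- [ES81] S. Even, Y. Shiloach. An on-line edge-deletion problem. *J. ACM* 28, 1981.
- [Heg06] P. Heggernes. Minimal triangulations of graphs: a survey. *Discrete Math.* 306, 2006.
- [HSG26] P. Heng, Y. Sun, J. Guo. An efficient recursive decomposition algorithm for undirected graphs. arXiv:2602.19189, 2026.
- [HTV05] P. Heggernes, J. A. Telle, Y. Villanger. Computing minimal triangulations in time O(n^α log n) = o(n^{2.376}). *SIAM J. Discrete Math.* 19, 2005.
- [KS06] D. Kratsch, J. Spinrad. Minimal fill in O(n^{2.69}) time. *Discrete Math.* 306, 2006.
- [Lei93] H.-G. Leimer. Optimal decomposition by clique separators. *Discrete Math.* 113, 1993.
- [Liu90] J. W. H. Liu. The role of elimination trees in sparse factorization. *SIAM J. Matrix Anal. Appl.* 11, 1990.
- [OAI26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
- [Oht76] T. Ohtsuki. A fast algorithm for finding an optimal ordering for vertex elimination on a graph. *SIAM J. Comput.* 5, 1976.
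- [OM02] K. Olesen, A. Madsen. Maximal prime subgraph decomposition of Bayesian networks. *IEEE Trans. Syst. Man Cybern. B* 32, 2002.
- [PS97] A. Parra, P. Scheffler. Characterizations and algorithmic applications of chordal graph embeddings. *Discrete Appl. Math.* 79, 1997.
- [RTL76] D. Rose, R. Tarjan, G. Lueker. Algorithmic aspects of vertex elimination on graphs. *SIAM J. Comput.* 5, 1976.
- [Tar85] R. Tarjan. Decomposition by clique separators. *Discrete Math.* 55, 1985.
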